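\documentclass[12pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\mathsf{T}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\col}{col}

\begin{document}

\title[Growth of $2$-class numbers]{On the growth of $2$-class numbers in $\mathbb{Z}_2$-extensions of real quadratic fields}
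\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $2^{a_n}$ be the $2$-class number of the $n$-th layer of the cyclotomic $\Z_2$-extension of $\Q(\sqrt m)$. We prove a lower bound for $a_n$ valid for every $m$, and show that for almost all $m$ it describes the whole sequence up to a small error. For such $m$ the sequence grows until the layer $\omega(m)+O(1)$ and is constant afterwards, so that Greenberg's conjecture holds. The invariant $\nu_2$ has normal order $\frac34(\log\log m)^2$ and Gaussian fluctuations.
\end{abstract}
\maketitle

\section{Introduction}

Let $m>1$ be odd and square-free, put $k=\Q(\sqrt m)$, and let
\[
k=k_0\subset k_1\subset\dots\subset k_\infty
\]
be the cyclotomic $\Z_2$-extension. The field $\Q(\sqrt{2m})$ has the same layers $k_n$ for $n\ge1$, so nothing is lost by taking $m$ odd. Write $A_n$ for the $2$-class group of $k_n$ and $|A_n|=2^{a_n}$. By Fukuda's theorem~\cite{Fu}, $a_n$ increases strictly up to some index $n_0\le\infty$ and is constant from there on. For large $n$ one has $a_n=\lambda_2(k)n+\nu_2(k)$ by \cite{FW}, and Greenberg's conjecture~\cite{Gr} predicts that $\lambda_2(k)=0$, that is, $n_0<\infty$.

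The conjecture has been verified for $m<10^4$ in \cite{Pa} and for $m<10^6$ in \cite{FKKS}. It is also known for special families, beginning with those of Ozaki and Taya~\cite{OT}. Recently Saito~\cite{Sai} treated a family with four prime factors, and Ozaki and Saito~\cite{OS} constructed examples with any number of prime factors. These families have density zero.

Sasaki~\cite{Sas} asked the finer question of which sequences $(a_0,a_1,\dots)$ arise, and found relations between their terms, mainly for prime $m$. Here we find the shape of the entire sequence for almost all $m$.

For an odd prime $p$, let $s_p$ be the largest power of $2$ with $p\equiv\pm1\pmod{4s_p}$. Let $r$ be the number of prime factors of $m$, and let $s_1\le\dots\le s_r$ be the numbers $s_p$ for $p\mid m$. Put
\[
\sigma=\sum_{i=1}^r s_i,\qquad G_n=\sum_{i=1}^r s_i\min\{n,r-i\}\quad(0\le n\le\infty).
\]
Our first result holds without exception.

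\begin{theorem}\label{thm:all}
For every $m$ we have $n_0\ge r-3$, and $a_n\ge G_n-\sigma\log_2(2\sigma)$ for all $n$.
\end{theorem}

The fields of \cite{Sai} have $r=4$ and $n_0=1$, so the constant $3$ cannot be lowered. Our main theorem says that both bounds are usually close to the truth.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$ such that the following hold for all $m$ outside a set of upper density at most $\varepsilon$.
\begin{enumerate}
\item $r-3\le n_0\le r+C$. In particular $\lambda_2(k)=0$.
\item $G_n-\sigma\log_2(2\sigma)\le a_n\le G_n+C\sigma$ for all $n\ge0$.
\item $G_\infty-\sigma\le\nu_2(k)\le G_\infty+C\sigma$.
\end{enumerate}
\end{theorem}

For almost all $m$ the error terms are $(\log\log m)^{1+o(1)}$, while $G_\infty$ has order $(\log\log m)^2$. This leads to a limit shape and a central limit theorem. We write $y_+=\max\{y,0\}$.

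\begin{theorem}\label{thm:stat}
Choose $m$ uniformly among the odd square-free integers in $(1,x]$, put $L=\log\log x$, and let $x\to\infty$.
\begin{enumerate}
\item For each $t>0$ we have, in probability,
\[
\frac{a_{\lfloor tL\rfloor}}{L^2}\longrightarrow
\frac34-\frac12(1-t)_+^2-\sum_{e\ge1}2^{e-2}(2^{-e}-t)_+^2 .
\]
\item The probability that $\lambda_2(k)=0$ tends to $1$, and each of
\[
\frac{n_0-L}{\sqrt L},\qquad
\frac{\nu_2(k)-\frac34L^2}{\frac12\sqrt{11}\,L^{3/2}}
\]
converges in law to the standard normal distribution.
\end{enumerate}
\end{theorem}

The upper bounds need $m$ to have many prime factors, and they say nothing about prime $m$.

In Section~\ref{sect:pres} we present an Iwasawa module of $k$ by an $r\times(r+1)$ matrix. We use Koch's presentations~\cite{Ko} and Fox calculus, which Mizusawa~\cite{Mi} applied to Iwasawa polynomials. In Section~\ref{sect:ideal} we prove Theorem~\ref{thm:all} and reduce Theorem~\ref{thm:main} to an inequality on the $2$-adic unit disc. The cyclicity of the dual module used there parallels results of Kraft and Schoof~\cite{KS} and Pagani~\cite{Pa} on units modulo cyclotomic units. Sections~\ref{sect:box} and~\ref{sect:pencil} supply character sum estimates and facts on random matrices. The inequality is proved near the boundary of the disc in Section~\ref{sect:outer}, and on the rest of the disc in Section~\ref{sect:inner}. The use of boxes of integers, and the idea of taking differences over cubes of quadratic twists to reach a bilinear character sum, are due to Smith~\cite{Sm1,Sm2}. We prove the version that we need directly. Section~\ref{sect:end} completes the proofs.

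Throughout, $\B_\infty=\bigcup\B_n$ is the cyclotomic $\Z_2$-extension of $\Q$. It has $s_p$ primes above $p$. We write $P$ for the set of primes dividing $m$, $p_1$ for the least $p\in P$ with $s_p=s_1$, and $S=s_r$. The letter $s$ denotes a power of $2$. We put
\[
\Lambda=\Z_2[[T]],\qquad\omega_n=(1+T)^{2^n}-1,\qquad\fb_s=(2,T^s)\subset\Lambda .
\]
The valuation $v$ on $\overline\Q_2$ has $v(2)=1$. For a matrix $M$ with at least as many columns as rows, $I(M)$ is its ideal of maximal minors.

\section{A presentation of the Iwasawa module}\label{sect:pres}

Fix a finite set $\Sigma\supseteq P$ of odd primes. Let $\cG$ be the Galois group of the maximal totally real pro-$2$ extension $\Q_\Sigma/\Q$ unramified outside $\Sigma\cup\{2\}$. For $\ell\in\Sigma\cup\{2\}$, let $D_\ell$ be the maximal pro-$2$ Galois group of $\Q_\ell$, and fix a decomposition map $D_\ell\to\cG$.

For $p\in\Sigma$, the group $D_p$ has an inertia generator $\tau_p$, a Frobenius lift $y_p$, and one relator $\rho_p=y_p\tau_py_p^{-1}\tau_p^{-p}$. The group $D_2$ has one relator $\rho_2$ and generators $\gamma,y_{-1},y_2$ lifting the local Artin symbols of $5,-1,2$. We take the first two in the inertia group. Then $y_{-1}$ and $y_2$ act trivially on $\B_\infty$, and $\gamma$ generates $\Gamma=\Gal(k_\infty/k)$. We identify $\gamma$ with $1+T$.

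Let $F$ be the free pro-$2$ group on $\gamma$ and the $\tau_p$. The characters of $\Q(\sqrt2)$ and the $\Q(\sqrt p)$ form the basis of $H^1(\cG,\F_2)$ dual to these elements, so $F\to\cG$ is a minimal presentation. Lift $y_{-1}$, $y_2$ and the $y_p$ to $F$. \emph{All these choices depend only on $\Sigma$, not on $m$.}

\begin{lemma}\label{lem:koch}
\begin{enumerate}
\item The kernel of $F\to\cG$ is normally generated by the $\rho_\ell$, $\ell\in\Sigma\cup\{2\}$, with any one of them omitted.
\item The subgroup $I_2$ of the inertia group of $D_2$ which fixes $\B_\infty$ is the normal closure of $y_{-1}$ in $D_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that a central $\F_2$-embedding problem for $\cG$ has a solution over $\Q$. A quadratic twist makes this solution real and unramified outside $\Sigma\cup\{2\}$. Hence $H^2(\cG,\F_2)$ embeds in the Brauer group of $\Q$. By reciprocity it embeds in $\bigoplus H^2(D_\ell,\F_2)$ with any one summand omitted. This gives (1); see \cite[Chapters 6 and 11]{Ko}.

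We have $D_2/I_2\simeq\Z_2^2$. Inflation $H^2(D_2/I_2,\F_2)\to H^2(D_2,\F_2)$ is injective, since the Hilbert symbol $(2,5)_2$ is $-1$. So $H^1(I_2,\F_2)^{D_2}$ has dimension $3-2=1$. It is spanned by the character of $\sqrt{-1}$, which is non-trivial on $y_{-1}$. This gives (2).
\end{proof}

Let $\partial_\gamma,\partial_p\colon F\to\Z_2[[F]]$ be the Fox derivatives. Define $\phi=\phi_m\colon F\to\Lambda^\times$ by $\phi(\gamma)=1+T$, $\phi(\tau_p)=-1$ for $p\in P$, and $\phi(\tau_p)=1$ otherwise. Thus $\phi(g)=\chi(g)\bar g$, where $\chi$ is the character of $k$ and $\bar g\in\Gal(\B_\infty/\Q)=\Gamma$. Put $dg=(\phi(\partial_pg))_{p\in P}\in\Lambda^P$. The fundamental identity of Fox calculus reads
\begin{equation}\label{eq:fox}
\phi(g)-1=T\phi(\partial_\gamma g)-2\sum_{p\in P}\phi(\partial_pg).
\end{equation}

\begin{definition}
Let $(e_p)$ be the standard basis of $\Lambda^P$. We put
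\[
B_p=d\rho_p=(\phi(y_p)-1)e_p+2\,dy_p,\qquad c=dy_{-1},\qquad b=dy_2 .
\]
Let $B$ be the matrix with columns $B_p$, $p\in P$. Let $\Lambda_0^P$ be the module of vectors whose coordinate sum lies in $T\Lambda$. It is free on $Te_{p_1}$ and the $e_p-e_{p_1}$.

If $m\equiv1\pmod8$, let $A_n^*=A_n$. Otherwise let $A_n^*$ be the quotient of $A_n$ by the subgroup generated by the class of the prime above $2$. We put $X=\varprojlim A_n^*$.
\end{definition}

The prime of $\B_n$ above $2$ is principal, so $|A_n|\le2|A_n^*|$.

\begin{proposition}\label{prop:pres}
\begin{enumerate}
\item If $m\not\equiv1\pmod8$, then $X\simeq\Lambda^P/\langle B_p\ (p\ne p_1),c,b\rangle$, and $B_{p_1}$ lies in the denominator.
\item If $m\equiv1\pmod8$, then $X\simeq\Lambda_0^P/\langle B_p\ (p\in P),c\rangle$, and $Tb$ lies in the denominator.
\item There are natural surjections $X/\omega_nX\to A_n^*\to X/(\omega_n/T)X$. If $a_{n+1}=a_n$, then $X=A_n^*$.
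\end{enumerate}
\end{proposition}
\begin{proof}
After killing the $\tau_p$ with $p\notin P$, we may assume $\Sigma=P$. The kernel of $F\to\Gamma$ is free on the $\Gamma$-conjugates of the $\tau_p$. Modulo the squares of these generators, its index two subgroup $\ker\phi$ is free on their quotients by a fixed one. Hence $d$ identifies the abelianization of this subgroup with $\Lambda_0^P$. By Lemma~\ref{lem:koch}, $\Lambda_0^P/\langle B_p\rangle$ is the Galois group of the maximal real abelian pro-$2$ extension of $k_\infty$ unramified outside $2$. The same lemma gives $B_{p_1}\in\langle B_p\ (p\ne p_1),c,b\rangle$, because $d\rho_2\in\langle c,b\rangle$.

If $m\equiv1\pmod8$, an inertia group of $k_\infty$ at $2$ is the image of $I_2$. Its conjugates span $\Lambda c$. It contains $[\gamma,y_2]$, which maps to $Tb$. This proves (2).

Otherwise write $\{y,y'\}=\{y_{-1},y_2\}$ with $\chi(y)=-1$. By \eqref{eq:fox}, $dy$ generates $\Lambda^P/\Lambda_0^P=\Z_2$. The decomposition groups of $k_\infty$ at $2$ span a submodule of $\Lambda_0^P\cap\langle c,b\rangle$. They span all of it, as one sees from $[\gamma,y]$ together with $y'$ or $y'y^{-1}$. This proves (1).

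The Galois group over $k_n$ of the field cut out by $X$ is $X\rtimes\langle\gamma^{2^n}\rangle$. We obtain $A_n^*$ by killing all conjugates of $\gamma^{2^n}$. Since $d[\gamma^{2^n},\tau_p]=\omega_ne_p$, the group $A_n^*$ is the quotient of $X$ by the image of $\omega_n\Lambda^P\subseteq\Lambda_0^P$. Now $\omega_n\Lambda_0^P\subseteq\omega_n\Lambda^P\subseteq(\omega_n/T)\Lambda_0^P$. Finally, if $a_{n+1}=a_n$, the norm gives $A_{n+1}^*\simeq A_n^*$, and Nakayama's lemma shows that the image of $\omega_n\Lambda^P$ is zero.
\end{proof}

We shall use the decomposition
\begin{equation}\label{eq:B}
B=\operatorname{diag}\bigl(\chi(y_p)(\bar y_p-1)\bigr)+2\cA,\qquad
\cA_{qp}=\phi(\partial_qy_p)+\delta_{qp}\frac{\chi(y_p)-1}{2}.
\end{equation}
Here $\bar y_p$ generates $\Gamma^{s_p}$, so $\bar y_p-1$ is congruent to a unit times $T^{s_p}$ modulo $2T$.

Let $A,\bar c,\bar b$ be the reductions of $\cA,c,b$ modulo $(2,T)$. Modulo this ideal, $\phi\partial_q$ and $\phi\partial_\gamma$ are the characters of $\sqrt q$ and $\sqrt2$. Therefore $\bar c_p=1$ exactly when $p\equiv3\pmod4$, and $\bar b_p=1$ exactly when $s_p=1$. Moreover $A$ is the R\'edei matrix: $(-1)^{A_{qp}}=(q/p)$ for $q\ne p$, and
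\begin{equation}\label{eq:redei}
\one^\tr A=0,\qquad A+A^\tr=\bar c\,\bar c^\tr+\operatorname{diag}(\bar c),
\end{equation}
where $\one=(1,\dots,1)^\tr$.

\section{The Fitting ideal}\label{sect:ideal}

Let $M_X$ be the $r\times(r+1)$ matrix presenting $X$ in Proposition~\ref{prop:pres}, and put $J=I(M_X)$. In both cases
\begin{equation}\label{eq:inJ}
I(B\mid2c)\subseteq J .
\end{equation}
In particular $J$ contains $\det B$, which is not divisible by $2$.

Put $J_j=\fb_{s_1}\cdots\fb_{s_j}$, with $J_j=\Lambda$ for $j\le0$. This ideal is generated by the monomials $2^{j-i}T^{s_1+\dots+s_i}$, $0\le i\le j$. Writing $\col$ for colength in $\Lambda$, we get
\begin{equation}\label{eq:col}
\col(J_j,2^n)=\sum_{i\le j}s_i\min\{n,j+1-i\}.
\end{equation}

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item The $j\times j$ minors of $M_X$ lie in $J_{j-2}$. In particular $J\subseteq J_{r-2}$.
\item If $X$ is finite, its Pontryagin dual is $\Lambda/J$, so its annihilator is $J$.
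\item If $X/\xi X$ is finite, it has length $\col(J,\xi)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Row $p$ of $B$ has entries in $\fb_{s_p}$. Each term of a $j\times j$ minor contains at least $j-2$ entries from distinct rows of $B$. This proves (1).

Write $J=gJ'$ with $J'$ of finite colength. The kernel of $M_X$ is generated by the vector of signed maximal minors divided by $g$. Hence $\operatorname{Ext}^2_\Lambda(X,\Lambda)=\Lambda/J'$, and this is the dual of the maximal finite submodule $X^0$ of $X$. This proves (2). The module $X/X^0$ has characteristic ideal $(g)$, and in (3) it has no $\xi$-torsion. So $X/\xi X$ has length $\col(J',\xi)+\col(g,\xi)=\col(J,\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
If $a_{n+1}=a_n$, then $X$ is finite and killed by $\omega_n$. Thus $\omega_n\in J\subseteq J_{r-2}$. The $(2,T)$-adic order of $\omega_n$ is $n+1$, so $n+1\ge r-2$.

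Next, $T^\sigma\in J_{r-2}$, and the coefficient $\binom{2^n}{j}$ of $T^{j-1}$ in $\omega_n/T$ has valuation $n-v(j)$. Hence $(J,\omega_n/T)\subseteq(J_{r-2},2^{n'})$, where $n'=(n-\lfloor\log_2\sigma\rfloor)_+$. Proposition~\ref{prop:pres}, Lemma~\ref{lem:J} and \eqref{eq:col} give
\begin{equation}\label{eq:lower}
a_n\ge\sum_{i\le r-2}s_i\min\{n',r-1-i\}\ge G_n-\sigma\log_2(2\sigma),
\end{equation}
as required.
\end{proof}

For the opposite inequalities we compare $J$ with $J_r$ at each point of the disc.

\begin{definition}
Let $\alpha\in\overline\Q_2$ with $0<v(\alpha)\le\infty$. The \emph{excess} of $m$ at $\alpha$ is
\[
\min_{f\in J}v(f(\alpha))-\sum_{p\in P}\min\{1,s_pv(\alpha)\}.
\]
\end{definition}

We use the Brian\c{c}on--Skoda theorem~\cite{LS} in the following form. If an ideal $I$ of a regular local ring has a reduction generated by two elements $f,g$, then the integral closure of $I^2$ lies in $(f,g)$. In dimension two, over an infinite residue field, two general combinations of the generators of an ideal of finite colength form such a reduction.

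\begin{proposition}\label{prop:sandwich}
Let $N\ge0$ be an integer. If the excess is at most $N$ whenever $v(\alpha)\ge1/S$, then $X$ is finite and
\[
\fb_S^{2N+3}J_r\subseteq J\subseteq J_{r-2}.
\]
\end{proposition}
\begin{proof}
For $v(\alpha)<1/S$ we have $v(\det B(\alpha))=\sigma v(\alpha)$, so the excess is at most $0$. Thus $J$ has no zero in the disc, and it has finite colength. We may assume $J\ne\Lambda$.

For $h\in\fb_S^NJ_r$ and every $\alpha$ we now have $v(h(\alpha))\ge\min_{f\in J}v(f(\alpha))$. This implies that $h$ is integral over $J$. Otherwise, on the normalized blow-up of $J$, the quotient of $h$ by a local generator of $J$ would have a pole along an exceptional curve. A curve of characteristic zero through a general closed point of that curve would give an $\alpha$ violating the inequality.

Extend scalars to the Witt ring of $\overline\F_2$, which is faithfully flat. After a general constant change of columns, write $M_X=(M'\mid c_1\mid c_2)$, where $f=\det(M'\mid c_1)$ and $g=\det(M'\mid c_2)$ generate a reduction of $J$. Then
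\[
\fb_S^{2N}J_r^2\subseteq(f,g).
\]
Let $J''$ be the ideal of $(r-1)\times(r-1)$ minors of $M'$. By the Hilbert--Burch theorem, $z\mapsto\det(M'\mid z)$ identifies the cokernel of $M'$ with $J''$. So $X\simeq J''/(f,g)$. We have $J''\subseteq J_{r-3}$ and $\fb_S^3J_{r-3}\subseteq J_r$. Hence $\fb_S^{2N+3}J_r$ annihilates $X$, and it lies in $J$ by Lemma~\ref{lem:J}.
\end{proof}

\begin{corollary}\label{cor:upper}
Under the same assumption, $a_n\le G_n+O_N(\sigma)$ for all $n$. If moreover at least $\log_2((2N+4)\sigma)$ of the $s_i$ equal $1$, then $n_0\le r+2N+4$.
\end{corollary}
\begin{proof}
The ideal $J_+=\fb_S^{2N+3}J_r$ is a product of $r'=r+2N+3$ ideals $\fb_s$, whose indices sum to some $\sigma'\le(2N+4)\sigma$. The constant term of $\omega_n/T$ is $2^n$. Comparing $T$-adic leading terms gives
\[
a_n-1\le\col(J_+,T)+\col(J_+,\omega_n/T)\le r'+\col(J_+,2^n).
\]
Formula \eqref{eq:col}, applied to $J_+$, gives the first claim.

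For the second, let $n\ge r'$. The term $\binom{2^n}{j}T^{j-1}$ lies in $J_+$ if $j>\sigma'$. Otherwise $i=v(j)\le\log_2\sigma'$, and the term is a multiple of $2^{r'-i}T^i\in J_+$. So $\omega_n/T\in J$ and $A_n^*=X$. Thus $a_n$ takes at most two values for $n\ge r'$, which forces $n_0\le r'+1$.
\end{proof}

\section{Boxes and character sums}\label{sect:box}

From now on $x$ is large, $L=\log\log x$, and $\Sigma$ is the set of all odd primes up to $2x$.

Given a large number $Y$, cut $(Y,\infty)$ into consecutive intervals $(Q,Q+Q/\log Q]$. A \emph{cell of height $Q$} is the set of primes in such an interval with prescribed values of $s_p$ and of $p\bmod4$. A single odd prime $p\le Y$ is also a cell. A \emph{box} is the set of products of one prime from each of $r$ distinct cells, no two of which lie in the same interval.

We give a box the uniform probability measure. Its $r$ primes are then independent, and we identify $P$ with the set of its cells. The $s_p$, $\bar b$ and $\bar c$ are constant on a box. There are $2^{r(r-1)/2}$ matrices satisfying \eqref{eq:redei}.

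\begin{proposition}\label{prop:box}
For each $\varepsilon>0$ there are $Y$ and $C_0$ such that, for large $x$, all but $\varepsilon x$ of the $m\le x$ lie in boxes with the following properties. The box is contained in $[1,2x]$. Each of its cells of height $Q$ has at least $Q/(\log Q)^3$ elements. Each value of $A$ has probability at most $C_02^{-r(r-1)/2}$.
\end{proposition}
\begin{proof}
Let $q_1<q_2<\cdots$ be the conductors of the real primitive characters whose $L$-function has a real zero greater than $1-c_1/\log q_i$. For small $c_1$, Landau's theorem gives $q_{i+1}>q_i^2$; see \cite[\S14]{Da}. We keep the boxes that contain an $m\le x$ satisfying these conditions:
\begin{enumerate}
\item[(i)] no two prime factors of $m$ lie in one interval, and $\sum_{p\mid m,\,p>Y}1/\log p\le1/4$;
\item[(ii)] for each $p\mid m$ with $p>Y$, both $s_p$ and the number of prime factors of $m$ up to $p$ are at most $(\log\log p)^2$;
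\item[(iii)] if $q_i$ has a prime factor above $Y$, then no divisor of $m$ arises from the odd part of $q_i$ by moving each prime within its cell.
\end{enumerate}
The upper density of failure tends to $0$ as $Y\to\infty$. For (i) this is a first moment bound. For (ii), the primes with $j\le\log\log p<j+1$ and $s_p>j^2$ have reciprocal sum $O(j^{-2})$. Also, the integers with more than $4^j$ prime factors below $\exp\exp2^{j+1}$ have proportion $O(2^{-j})$. For (iii), a cell of height $Q$ has reciprocal sum $O((\log Q)^{-2})$, and $q_i$ has a prime factor $\gg\log q_i$. So the density is $O(\sum_i(i+\log Y)^{-2})$.

The first two properties follow from (i), (ii) and the Siegel--Walfisz theorem. For the third, consider a non-empty product of distinct symbols $(q/p)$ with $q<p$ in $P$. Let $p$ be the largest prime involved. Suppose that its cell has height $Q>Y_1$, where $Y_1$ is large in terms of $Y$. We claim that the product has mean at most $\exp(-(\log Q)^{1/11})$ in absolute value.

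If a factor $(q/p)$ has $q>\exp((\log Q)^{1/10})$, fix all primes except $p$ and $q$, and apply the bound
\[
\sum_{q\le Q_1}\sum_{p\le Q_2}f(q)g(p)\Bigl(\frac qp\Bigr)\ll Q_1Q_2(Q_1^{-1/3}+Q_2^{-1/3})\qquad(|f|,|g|\le1)
\]
of \cite[Lemma 15]{FK}. Otherwise fix all primes except $p$, and detect its cell by characters modulo $8s_p$. We obtain sums over $p$ of non-principal characters of modulus at most $\exp((\log Q)^{1/9})$. By (iii), only finitely many exceptional characters, depending on $Y$, can occur. So the prime number theorem for characters \cite[\S20]{Da} proves the claim.

At most $2^{j^2}$ products have the $j$-th prime as their largest. By (ii), their means are at most $2^{-j^2-j}$ when $Q>Y_1$. Only boundedly many products remain. Fourier inversion finishes the proof.
\end{proof}

The \emph{lower} and \emph{upper windows} are the ranges $L/5\le\log\log p\le2L/5$ and $3L/5\le\log\log p\le4L/5$. A \emph{class of level $s$} is the set of $p\in P\smallsetminus\{p_1\}$ with $s_p=s$, with a given residue modulo $4$, and with cell in a given window.

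\begin{definition}
Let $s_0$ be a large power of $2$. A box as in Proposition~\ref{prop:box} is \emph{regular} if:
\begin{enumerate}
\item $r\le2L$ and $S\le s_0L$;
\item each class of level $s\le4L/s_0$ has at least $L/(50s)$ elements;
\item at most $s_0^2$ indices have $s_p>L/s_0$, and for these the numbers $\log\log p$ are at least $\sqrt L$ and differ from each other by at least $\sqrt L$.
\end{enumerate}
\end{definition}

We have, uniformly in $s$ and for either sign (see \cite{No}),
\begin{equation}\label{eq:norton}
\sum_{p\le z,\ p\equiv\pm1\ (4s)}\frac1p=\frac{\log\log z+O(\log2s)}{2s}.
\end{equation}
A class of level $s$ therefore has expected size about $L/(20s)$. Apply the Tur\'an--Kubilius inequality for (2), and first moment bounds for (1) and (3). They show that regularity excludes a further proportion $O(1/s_0)+o(1)$ of the $m\le x$. Note that $C_0$ does not depend on $s_0$.

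The next lemma says that Fox derivatives oscillate like residue symbols.

\begin{lemma}\label{lem:bilinear}
Let $K\subset\Q_\Sigma$ be abelian over $\Q$, of degree $D\le L^2$ and conductor $\ff$, where $\ff$ has at most $j$ odd prime factors. Let $q$ and $p$ range over cells of a regular box, of heights $Q_1$ and $Q_2$, with
\[
\log Q_1\ge\tfrac12e^{\sqrt L},\qquad\log(\ff Q_1)\le e^{-\sqrt L/2}\log Q_2 .
\]
Let $\psi$ be a non-zero linear form on $\F_2[\Gal(K/\Q)]$. Let $f,g$ be bounded by $1$ and supported on primes split in $K$. If $x$ is large in terms of $j$, then
\[
\bigl|\E\,f(q)g(p)(-1)^{\psi(\partial_qy_p)}\bigr|\le\exp(-L^{10}).
\]
\end{lemma}
\begin{proof}
Regard $\partial_q$ as a cocycle on $F$ with values in $\F_2[\Gal(K/\Q)]$. For split $q$, it kills $\rho_\ell$ for every odd $\ell\nmid\ff$. Sort the $q$ into at most $2^{Dj}$ sets according to the values of $\partial_q$ on the other $\rho_\ell$ with $\ell$ odd. In one such set fix an element $q_0$.

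Then $\partial_q-\partial_{q_0}$ descends to $\cG$, and $\chi_q=(-1)^{\psi(\partial_q-\partial_{q_0})}$ is a Hecke character of $K$ of order at most two. The cocycle $\partial_q$ sends a conjugate $h\tau_qh^{-1}$ to $h$, and it kills the conjugates of $\tau_\ell$ for $\ell\nmid\ff q$. So $\chi_q$ is unramified outside $2\ff qq_0$, and $\chi_q\chi_{q'}$ is ramified above $q$ when $q'\ne q$.

Up to a sign depending only on $p$, our symbol is $\chi_q(\mathfrak p)$ for a fixed prime $\mathfrak p\mid p$ of $K$. By Cauchy--Schwarz, the square of the sum over this set of $q$ and all $p$ is
\[
\ll Q_2\sum_{q,q'}\Bigl|\sum_{\mathfrak a}\chi_q(\mathfrak a)\chi_{q'}(\mathfrak a)e^{-N\mathfrak a/Q_2}\Bigr|,
\]
where $\mathfrak a$ runs over the ideals of $K$. For $q=q'$ the inner sum is $O(Q_2(1+\log Q_2)^D)$, since $\zeta_K\le\zeta^D$ on $(1,\infty)$. For $q\ne q'$, Mellin inversion and the convexity bound \cite{Ra} give $(\ff Q_1)^{O(D)}Q_2^{1/2}\le Q_2^{2/3}$. The mean is therefore $\ll2^{Dj}(2\log x)^{D+6}Q_1^{-1/2}$, which suffices.
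\end{proof}

\section{Pencils of R\'edei matrices}\label{sect:pencil}

In this section we fix a regular box and take $A$ to be \emph{uniform} among the solutions of \eqref{eq:redei}. By Proposition~\ref{prop:box}, our probability bounds hold on the box itself after multiplication by $C_0$. The solutions form a coset of the space of symmetric forms on $\F_2^P/\langle\one\rangle$. In particular, the restriction of $A$ to $P\smallsetminus\{p_1\}$ is uniform in a coset of the symmetric matrices.

\begin{definition}
Put $P_s=\{p\in P:s_p\ge s\}$ and $n(s)=\#\{p\in P:s_p=s\}$. Let $E$ be the diagonal matrix with $E_{pp}=1$ if $s_p=s$ and $E_{pp}=0$ otherwise. Using only the indices in $P_s$, define
\[
\Pi_s(u)=(uE+A\mid\bar c).
\]
At level $s=1$ we also define $\Pi^*(u)$. It consists of $(uE+A\mid\bar c\mid\bar b)$ on the indices $P\smallsetminus\{p_1\}$, with one extra row equal to
\[
(u\bar b^\tr\mid\one^\tr\bar c\mid\one^\tr\bar b)\ \text{ if }m\not\equiv1\ (8),\qquad
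(\bar b^\tr\mid0\mid0)\ \text{ if }m\equiv1\ (8).
\]
Here the sums $\one^\tr\bar c$ and $\one^\tr\bar b$ run over all of $P$. In the second case, $\Pi^\square$ is $\Pi^*$ without its last column.

We call $A$ \emph{$d$-good at level $s$} if the maximal minors of $\Pi_s$ have a non-zero gcd of degree at most $d$, and one of them has degree at least $n(s)-d$. For $s=1$ we impose the gcd condition on $\Pi^*$ as well.
\end{definition}

\begin{lemma}\label{lem:kron}
Let $V_1$ be a hyperplane in an $\F_2$-space $V$. Let $E,A_0$ be bilinear forms on $V_1\times V$, where $E$ has rank $n$ and is symmetric on $V_1\times V_1$. Let $A$ be $A_0$ plus a uniform symmetric form on $V$. With probability $1-O(2^{-d/2}+2^{-n/2})$, the maximal minors of $uE+A$ have a non-zero gcd of degree at most $d$, and one of them has degree at least $n-1-d$.
\end{lemma}
\begin{proof}
Let $H\subseteq V_1$ and $H'\subseteq V$ be the left and right radicals of $E$, of dimensions $h$ and $h+1$. The form $E$ identifies $\bar V=V_1/H$ with the dual of $V/H'$. It induces on $\bar V$ a symmetric form whose radical has dimension at most one. On $Z=\{z\in V_1:A(z,H')=0\}$, the forms $E$ and $A$ define maps $f_0,f_1\colon Z\to\bar V$.

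For $\delta\in\{0,1\}$ and $e'=e-\delta$, we count pairs $W\subseteq Z$, $U\subseteq\bar V$ of dimensions $e,e'$ with $f_0W+f_1W\subseteq U$. Equivalently, $W\subseteq V_1$ projects into $U$ and $A(W,U^\perp)=0$, where $U^\perp\subseteq V$. Put $R=W\cap U^\perp$. Let $j$ be the dimension of its image $\bar R\subseteq U$, let $i=\dim(R\cap H)$, and let $\rho=i+j$. For given $W$ and $U$, the probability that $A(W,U^\perp)=0$ is at most
\[
2^{-e(n+h+1-e')+\binom\rho2}.
\]

The number of flags $\bar R\subseteq U\subseteq\bar R^\perp$ in $\bar V$ is $O(2^{e'(n-e')-\binom j2})$. If $\bar R$ meets the radical trivially, this follows by choosing a basis of $\bar R$ one vector at a time and then choosing $U$. Otherwise, divide by the radical and use $j-1\le n-e'$.

Given the flag, there are $O(2^{\rho(h-i)})$ choices of $R$, and then $O(2^{(e-\rho)(h-\delta)})$ choices of $W$. The product of these four bounds is
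\[
O\bigl(2^{-e-\delta(n-e')-\binom{i+1}2}\bigr).
\]
So the expected number of pairs is $O((e+1)2^{-e-\delta(n-e')})$. With the stated probability, there is no pair with $\delta=1$, and no pair with $\delta=0$ and $e\ge\min\{d+1,n\}$.

In that event $\dim Z=n-1$, so $A$ pairs $V_1/Z$ perfectly with $H'$. Hence the maximal minors of $uf_0+f_1$ are linear combinations of those of $uE+A$. Kronecker's normal form of $u_1f_0+u_0f_1$ consists of a regular block of size at most $d$ and a block which is injective at every point of $\mathbb P^1$. Its maximal minors are thus binary forms of degree $n-1$ whose gcd has degree at most $d$. Both claims follow.
\end{proof}

\begin{proposition}\label{prop:good}
For $s\le L/s_0$, the matrix $A$ is $d$-good at level $s$ with probability $1-O(2^{-d/2}+2^{-n(s)/2})$.
\end{proposition}
\begin{proof}
For $s\ge2$, apply Lemma~\ref{lem:kron} to $V=\F_2^{P_s}$ and $V_1=\ker\bar c$.

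For $s=1$, note that $E\one=\bar b$ and $A\one\in\F_2\bar c$. Put $V_0=\ker\bar b\cap\ker\bar c$. If $m\not\equiv1\pmod8$, take $V=\F_2^P/\langle\one\rangle$ and $V_1=V_0$. Otherwise take $V=\ker\bar b/\langle\one\rangle$ and $V_1=V_0/\langle\one\rangle$. The pencil on $V_1\times V$ is obtained from $\Pi^*$ by eliminating its two constant columns and, in the second case, its constant row.

Next replace row $p_1$ of $\Pi_1$ by the sum of the rows, and column $p_1$ by the sum of the columns indexed by $P$. This shows that $\Pi_1$ is equivalent over $\F_2$ to $\Pi^*$ with its last column multiplied by $u$ and, in the second case, its extra row also multiplied by $u$. In all cases $E$ has rank $n(s)+O(1)$ on $V_1\times V$, so the lemma applies with $d+O(1)$ in place of $d$.
\end{proof}

Let $\Pi$ be $\Pi_s$ with $s\ge2$, or $\Pi^*$ or $\Pi^\square$ with $s=1$. Let $\beta\in\overline\F_2$. Choose bases over $\F_2(\beta)$ of the left and right kernels of $\Pi(\beta)$. Let $z_p$ and $w_p$ be the vectors formed by the $p$-th coordinates of these two bases, and let $\mathcal V$ be the space of all pairs of vectors of these lengths. We call $\Pi(\beta)$ \emph{rich} if, on each class $\mathcal C$ of level $s$ or $2s$, the pair $(z_p,w_p)$ takes every value in $\mathcal V$ at least $|\mathcal C|/(2|\mathcal V|)$ times.

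\begin{proposition}\label{prop:rich}
Let $s\le2L/s_0$ and $D\ge1$. The probability that $|\mathcal V|\le2^D$ and $\Pi(\beta)$ is not rich is at most $2^{O(D^2)}\exp(-2^{-D}L/(800s))$.
\end{proposition}
\begin{proof}
Fix the dimensions of the kernels. Put $P'=P_s\smallsetminus\{p_1\}$, $\zeta_p=(z_p,w_p)$ and $\pi(z,w)=(0,w)$. By \eqref{eq:redei}, the kernel equations imply that for some $\xi,\xi'\in\mathcal V$,
\begin{equation}\label{eq:zeta}
\sum_{q\in P'}\zeta_qA_{qp}=(\beta E_{pp}+\bar c_p\pi)\zeta_p+\bar c_p\xi+\bar b_p\xi'\qquad(p\in P').
\end{equation}
Fix $\xi$, $\xi'$ and an $\F_2$-subspace $\mathcal U\subseteq\mathcal V$; there are $2^{O(D^2)}$ choices. A given family $(\zeta_p)$ spanning $\mathcal U$ satisfies \eqref{eq:zeta} with probability at most $2^{D^2}|\mathcal U|^{-|P'|}$. By Chernoff's bound, the families which take a given value fewer than $|\mathcal C|/(2|\mathcal U|)$ times on $\mathcal C$ form a proportion at most $\exp(-2^{-D}|\mathcal C|/8)$ of $\mathcal U^{P'}$. So, outside an event of the stated probability, $\zeta$ takes every value in its span $\mathcal U$ often enough on every class.

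The left side of \eqref{eq:zeta} lies in $\mathcal U$. Taking differences within the classes of level $s$, we see that $\mathcal U$ is stable under $\beta$ and under $\beta+\pi$. Hence $\mathcal U$ is the direct sum of the $\F_2(\beta)$-spans of the $z_p$ and of the $w_p$. No non-zero kernel vector vanishes on $P'$, because the extra row is non-zero and the extra columns are independent. Thus $\mathcal U=\mathcal V$.
\end{proof}

\section{The excess near the boundary}\label{sect:outer}

In this section we prove the following.

\begin{proposition}\label{prop:outer}
Let $s_0$ be large in terms of $\varepsilon$ and $C_0$, and let $x$ be large. On every regular box, with probability at least $1-\varepsilon$, the excess is at most $1$ whenever $1/S\le v(\alpha)\le1/s_0$.
\end{proposition}

Fix $s$ with $s_0\le s\le S$, and put $t=s/4$. Let $s'$ be the least value of $s_p$ on $P_s$. Call $p\in P_s$ \emph{minimal} if $s_p=s'$, and let $n'$ be the number of minimal indices. Restrict $(\cA\mid c)$ to $P_s$ and reduce it modulo $(2,T^t)$. Multiply each minimal row by $u_0$ and add $u_1$ to its diagonal entry. Call the result $\cP(u_0,u_1)$.

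We view $\cP$ as a map of vector bundles
\[
\mathcal O^{|P_s|+1}\longrightarrow\mathcal O(1)^{n'}\oplus\mathcal O^{|P_s|-n'}
\]
on $\mathbb P^1$. After twisting by $\mathcal O(n'-1)$, both sides have spaces of sections of rank $n'(|P_s|+1)$. Let $\Delta_s\in\F_2[T]/(T^t)$ be the determinant of the map on sections. It is a polynomial in the entries of $(\cA\mid c)$, homogeneous of degree $n'$ in $c$.

Suppose that such a pencil, over a field or a discrete valuation ring, has a cokernel of finite length. Then its kernel is $\mathcal O(-n')$, generated by the signed minors. Since $\mathcal O(-1)$ has no cohomology, we obtain:
\begin{equation}\label{eq:length}
\text{the map on sections has a cokernel of the same length.}
\end{equation}

\begin{lemma}\label{lem:delta}
If $\Delta_s\ne0$, the excess is at most $1$ whenever $2/3\le sv(\alpha)\le4/3$.
\end{lemma}
\begin{proof}
Divide row $p$ of $(B\mid2c)(\alpha)$ by an element of valuation $\min\{1,s_pv(\alpha)\}$. Then reduce modulo $\alpha^t$, whose valuation is at most $1/3$. By \eqref{eq:B}, a row with $s_p<s$ becomes a unit times $e_p$.

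Put $\eta=(1+\alpha)^{s'}-1$, so that $v(\eta)\ge2/3$. For $s_p>s'$, the value of $\bar y_p-1$ is divisible by $\eta(\eta+2)$ and has valuation at least $4/3$. For $s_p=s'$, the value of $\chi(y_p)(\bar y_p-1)$ is $\eta$ times a number congruent to $1$ modulo $(2,\eta)$. So the block on $P_s$ becomes $\cP(u_0,u_1)$, where $(u_0:u_1)=(2:\eta)$ and one coordinate is a unit.

The cokernel of this block is a quotient of the cokernel on sections. Its Fitting ideal therefore contains $\Delta_s(\alpha)\not\equiv0\pmod{\alpha^t}$. Some normalized maximal minor thus has valuation below $1/3$. Now use \eqref{eq:inJ}.
\end{proof}

Call a pair $(q,p)$ in $P_s$ \emph{active} if $\log\log q\ge\sqrt L$ and $\log\log p-\log\log q\ge\sqrt L$ throughout their cells. Let $*$ be the involution $1+T\mapsto(1+T)^{-1}$.

\begin{lemma}\label{lem:active}
Work modulo $(2,T^t)$. Let $\mathcal D$ consist of $A$, the vector $c$, the sums $\cA_{pq}+\cA_{qp}^*$ for active $(q,p)$, and the entries of $\cA$ on $P_s$ that belong to no active pair. Up to an error $e^{-L}$ in total variation, the elements $\theta_{qp}=\cA_{qp}-A_{qp}$ for active $(q,p)$ are uniform in $T\F_2[T]/(T^t)$, independent of each other and of $\mathcal D$.
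\end{lemma}
\begin{proof}
Let $K\subset\B_\infty$ have degree $t$, so that $\F_2[\Gal(K/\Q)]=\F_2[T]/(T^t)$. Each $q\in P_s$ splits in $K$, and $\partial_q$ descends to $\cG$ as in Lemma~\ref{lem:bilinear}. Its coefficient at the identity cuts out a field $K(\sqrt{\pi_q})$. Here $\pi_q$ is totally positive, and the chosen prime $\mathfrak q\mid q$ is the only odd prime where it has odd valuation.

The coefficient of $g$ in $\cA_{qp}$ is the residue symbol $(g\pi_q/\mathfrak p)$. The coefficient of $g^{-1}$ in $\cA_{pq}$ is $(\pi_p/g\mathfrak q)$. By Hilbert reciprocity, $\cA_{pq}+\cA_{qp}^*$ depends only on the square classes of $\pi_p$ and $\pi_q$ at $2$.

Consider these square classes, the $c_p$, the $\phi(\partial_py_p)$, and the entries and Legendre symbols of the inactive pairs. Together they take $\exp(O(L^4))$ values. Fix all primes except an active pair $(q,p)$. The indicator of a given value then has the form $f(q)g(p)$. So Lemma~\ref{lem:bilinear} bounds its correlation with any non-trivial character of the active entries $\cA_{qp}$ by $\exp(-L^{10})$. There are $\exp(O(L^4))$ characters. Apply Fourier inversion, and then condition on the constant terms of the active entries.
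\end{proof}

\begin{lemma}\label{lem:remez}
Let $f(\theta_1,\theta_1',\theta_2,\theta_2',\dots)$ be a polynomial over $\F_2[[T]]$. Suppose that some monomial of degree at most $\mu$ has a coefficient of order at most $\mu$. Put $W=(4\mu+1)^{4\mu}$. If the $\theta_i$ are independent and uniform in $T\F_2[[T]]$ and $\theta_i'=\theta_i^*$, then
\[
\Pr\bigl(f\equiv0\bmod T^t\bigr)\le W\,2^{-(t-4\mu)/(2W)}.
\]
\end{lemma}
\begin{proof}
Put $T_+=T+T^*=T^2/(1+T)$. Write $\theta=T_+\xi+T\eta$ and $\theta'=T_+\xi+T^*\eta$, with $\xi,\eta$ uniform in $\F_2[[T_+]]$. The inverse substitution has denominator $T^3$. So, as a polynomial in the new variables, $f$ has content $T^e$ with $e\le4\mu$. Its part of degree $j$ is divisible by $T^j$. Hence the reduction of $f/T^e$ modulo $T$ has degree at most $e$.

Choose a monomial of top degree in this reduction, and fix all variables not occurring in it. At most $e$ variables $x_1,x_2,\dots$ remain, and the reduction stays non-zero. If none remain we are done. Otherwise substitute $x_i\mapsto x_i+x_1^{(e+1)^{i-1}}$ for $i\ge2$. This preserves the measure and makes the reduction monic in $x_1$, of degree at most $W$.

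Fix $x_2,x_3,\dots$. By Hensel's lemma, $f/T^e$ has the same order as a monic polynomial in $x_1$ of degree at most $W$. So $T^t\mid f$ forces $x_1$ to agree with one of its roots to order $(t-e)/W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
By Lemma~\ref{lem:delta}, it suffices to show that $\Delta_s\ne0$ for all $s_0\le s\le S$. Given $\mathcal D$, we regard $\Delta_s$ as a polynomial in the $\theta_{qp}$ and $\theta_{qp}^*$, and we verify the hypothesis of Lemma~\ref{lem:remez}.

\emph{The range $s\le L/s_0$.} Put $y=\min\{s,L/s\}\ge s_0$ and $d=\lfloor(\log y)^{1/4}\rfloor$. Let $\cP_0$ be the reduction of $\cP$ modulo $T$. It is the homogeneous form of $\Pi_s$. Its kernels at infinity restrict isomorphically to those of $\Pi_{2s}(0)$.

If $A$ is $d$-good at level $s$, the cokernel of $\cP_0$ has length at most $2d$. Its support consists of points of degree at most $d$, and $|\mathcal V|\le2^{3d}$ at each of them. By Propositions~\ref{prop:good} and~\ref{prop:rich}, outside probability $O(C_02^{-d/2})$ we may assume that $A$ is $d$-good and that richness holds at all these points.

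Let $\Theta$ be a matrix over $\overline\F_2$ supported on $\mathcal C\times\mathcal C'$, where $\mathcal C$ and $\mathcal C'$ are classes of level $2s$ in the lower and upper window. All these pairs are active. Consider $\cP_0+\delta\Theta$ over $\overline\F_2[[\delta]]$. Take a point of the support, with local parameter $\varpi$. By the Smith normal form of $\cP_0$, the cokernel there is presented by a matrix congruent to
\[
\bigl(\operatorname{diag}(\varpi^{j_1},\dots,\varpi^{j_\kappa})\mid0\bigr)+\delta\Theta_0\pmod{\delta(\varpi,\delta)},\qquad1\le j_1\le\dots\le j_\kappa .
\]
Here $\Theta_0=\sum\Theta_{qp}z_qw_p^\tr$, and by richness $\Theta\mapsto\Theta_0$ is surjective.

For $j\ge1$, form the pencil whose $i$-th row is $e_i$, $u_1e_i+u_0\Theta_{0,i}$ or $\Theta_{0,i}$ according as $j_i<j$, $j_i=j$ or $j_i>j$. It is an open condition on $\Theta_0$ that all these pencils have full rank on $\mathbb P^1$. It holds for $\Theta_{0,i}=e_{i+1}$. So we can choose $\Theta$ satisfying it at every point of the support.

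Take any valuation centred at $(\varpi,\delta)$, and divide the $i$-th row by whichever of $\varpi^{j_i}$ and $\delta$ has smaller value. The reduction has full rank. Since $\sum j_i\le2d$, the ideal $(\varpi,\delta)^{2d}$ is integral over the ideal of maximal minors. By Brian\c{c}on--Skoda, $(\varpi,\delta)^{4d}$ kills the local cokernel. The total length of the cokernel is therefore $O(d^3)$, and by \eqref{eq:length} the determinant has order $O(d^3)$ in $\delta$.

Thus $\Delta_s$ has a monomial of degree $O(d^3)$ with unit coefficient. Lemma~\ref{lem:remez} applies with $W=y^{o(1)}$ and $t\ge y/4$, and gives $\Pr(\Delta_s=0)\ll C_02^{-d/2}+e^{-L}$. The series $\sum_j2^{-j^{1/4}/4}$ converges. So the sum over $s$ in this range is below $\varepsilon/2$ for large $s_0$ and $x$.

\emph{The range $s>L/s_0$.} There are $O(\log s_0)$ such $s$. For each of them $|P_s|\le s_0^2$, and any two indices form an active pair. Fix an index $q$ with $s_q=S$, and a power $t_0$ of $2$ with $2^{3-t_0}<\varepsilon/4$.

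Suppose that $c_q\equiv0\pmod{(2,T^{t_0})}$, and let $K\subset\B_\infty$ have degree $t_0$. By Lemma~\ref{lem:koch}(2), $\partial_q$ vanishes on the inertia group at $2$. So $K(\sqrt{\pi_q})/K$ is ramified only at $\mathfrak q$. By class field theory, all units of $K$ are squares modulo $\mathfrak q$. Thus $q$ splits completely in the field $K'$ generated by their square roots.

We have $[K':K]=2^{t_0}$, and $K'\cap\Q(\zeta_{8S})$ has degree at most $4$ over $K$. The field $K'(\zeta_{8S})$ is Galois over $\Q$, has degree $O(L)$, and is unramified at odd primes. By Stark's theorem~\cite{St}, an exceptional zero of its zeta function would come from one of its three quadratic subfields, so there is none. Since $\log q\ge e^{\sqrt L}$, the effective Chebotarev theorem~\cite{LO} bounds the probability of our supposition by $2^{3-t_0}$. We may therefore assume that $c_q$ has order less than $t_0$.

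For a diagonal matrix $g$, the substitution $(\cA,c)\mapsto(g\cA g^{-1},gc)$ multiplies $\Delta_s$ by a fixed character of $g$. Hence the coefficient of a monomial in the off-diagonal entries of $\cA$ is a single monomial in $c$ times a polynomial in the diagonal entries.

Order $P_s$ by increasing $s_p$, with $q$ last. Take $c=e_q$, and take off-diagonal entries $1$ just above the diagonal and $0$ elsewhere. The pencil then has full rank on $\mathbb P^1$ whatever the diagonal is, so its determinant is non-zero by \eqref{eq:length}. It follows that, for the actual diagonal and $c$, some monomial in the off-diagonal entries has coefficient $c_q^{n'}$ times a unit.

Translating the variables preserves the content and the degree. So Lemma~\ref{lem:remez} applies with $\mu$ bounded in terms of $s_0$ and $t_0$. As $t\ge L/(4s_0)$, the remaining probability is $o(1)$.
\end{proof}

\section{The excess on the rest of the disc}\label{sect:inner}

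We now fix $s_0$ and consider $v(\alpha)\ge1/s_0$. Here the reduction of $\cA$ modulo $2$ is not enough, and we need its higher $2$-adic digits.

Put $u=T^s/2$. Let $R_1=\Lambda[u]$, and for $s\ge2$ let $R_s=\Lambda[u,u']$ with $u'=2/T^{s/2}$. If $s$ is least with $sv(\alpha)\ge1$, then $\alpha$ defines a homomorphism $R_s\to\overline\Z_2$. Its centre is a maximal ideal containing $2$, $T$ and, for $s\ge2$, $u'$. This ideal is determined by the residue $\beta\in\overline\F_2$ of $u$. Let $(R,\fm)$ be the completion of $R_s$ there. The ring $R$ is flat over $\Z_2$. Also $R[1/2]$ is regular of dimension one, because $R_s$ is excellent and $R_s[1/2]$ is a localization of $\Lambda$.

\begin{definition}
For $s\ge2$, let $M_s$ be $(B\mid2c)$ with row $p$ divided by $2$ if $s_p\ge s$, and by $T^{s_p}$ otherwise.

For $s=1$, start from the columns $B_p$ ($p\ne p_1$), $2c$, $2b$. Replace row $p_1$ by the sum of all rows, divided by $2$ if $m\not\equiv1\pmod8$ and by $T$ otherwise. Divide the other rows by $2$, and call the result $M^*$. If $m\equiv1\pmod8$, let $M^\square$ be $M^*$ without its last column.
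\end{definition}

By \eqref{eq:fox}, the coordinates of $B_p$ sum to $T\phi(\partial_\gamma y_p)$. Those of $2\,dy_j$ sum to $T\phi(\partial_\gamma y_j)+1-\chi(y_j)$ for $j=-1,2$. So these matrices have entries in $R_s$. Modulo $2$, the matrices $M^*$ and $M^\square$ reduce to $\Pi^*$ and $\Pi^\square$. Modulo $(2,T,u')$, the matrix $M_s$ has rows $e_p$ for $p\notin P_s$ and has the block $\Pi_s$ on $P_s$.

For $s=1$, Proposition~\ref{prop:pres} gives
\begin{equation}\label{eq:inJ1}
\begin{aligned}
2^rI(M^*)&\subseteq JR_1&&\text{if }m\not\equiv1\pmod8,\\
2^r\bigl(uI(M^*),\det M^\square\bigr)&\subseteq JR_1&&\text{if }m\equiv1\pmod8.
\end{aligned}
\end{equation}
In the second line we used $Tb=u\cdot2b$.

Let $M$ be one of $M_s,M^*,M^\square$, and let $\Pi$ be the corresponding pencil. On a box, $M\bmod\fm$ depends only on $A$. For each value of $A$, fix an invertible submatrix of $M\bmod\fm$ of maximal size, the \emph{pivot}. Let $\Sch(M)$ be its Schur complement. It has entries in $\fm$, and $I(\Sch(M))=I(M)$. For $h\ge1$ and any $\Theta$,
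\begin{equation}\label{eq:schur}
\Sch(M+2^h\Theta)\equiv\Sch(M)+2^h\sum_{i,j}\Theta_{ij}z_iw_j^\tr\pmod{2^h\fm}.
\end{equation}
Here $z_i$ and $w_j$ are the coordinates of suitable bases of the kernels of $M\bmod\fm$. On $P_s\smallsetminus\{p_1\}$ they are the vectors of Section~\ref{sect:pencil}.

\begin{theorem}\label{thm:digit}
Fix $s$, $\beta$, $h\ge1$ and a matrix size. Let $\Xi$ be a continuous character of the additive group of matrices of this size over $R$. Assume that $\Xi$ is trivial on matrices with entries in $2^h\fm$, but not on those with entries in $2^hR$. For large $x$, consider a regular box and a matrix $A_0$ for which $\Pi(\beta)$ is rich and $\Sch(M)$ has the given size. Then
\[
\bigl|\E\,1_{A=A_0}\,\Xi(\Sch(M))\bigr|\le\exp(-L^9).
\]
\end{theorem}
\begin{proof}
Choose $z,w$ with $\Xi(2^hzw^\tr)=-1$. By richness there are distinct indices $i_1,\dots,i_h,q$ in the lower window and $p$ in the upper window, all in classes of level $s$, with
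\[
(z_{i_l},w_{i_l})=(0,0),\qquad(z_q,w_q)=(z,0),\qquad(z_p,w_p)=(0,w).
\]
Call these $h+2$ indices \emph{variable}, and fix the primes at all other indices.

\emph{Reduction to a matrix of bounded size.} Inside the pivot, choose an invertible submatrix $M_0$ of maximal size that avoids the variable rows and columns. Let $M^\flat$ be its Schur complement in $M$. Then $M^\flat$ has bounded size, and $\Sch(M)$ is a Schur complement of $M^\flat$.

So $\Xi(\Sch(M))$ is a function of $M^\flat$ modulo a fixed open ideal containing $2^h\fm$. Extend this function by zero outside the residue class of $M^\flat$ modulo $\fm$, and expand it in additive characters. The number of terms is bounded. By \eqref{eq:schur}, each character $\Xi'=\prod\Xi'_{ij}$ that occurs satisfies $\Xi'_{ij}(2^h\theta)=\Xi(2^h\theta z_iw_j^\tr)$. Therefore:
\begin{enumerate}
\item[(a)] every $\Xi'_{ij}$ is trivial on $2^h\fm$;
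\item[(b)] if $i,j$ are both variable and $(i,j)\ne(q,p)$, then $\Xi'_{ij}$ is trivial on $2^hR$;
\item[(c)] $\Xi'_{qp}(2^h)=-1$.
\end{enumerate}
It suffices to bound the mean of $\Psi=1_{A=A_0}\Xi'(M^\flat)$.

\emph{Differences over cubes.} Apply Cauchy--Schwarz once for each variable index. This bounds $|\E\Psi|^{2^{h+2}}$ by an average over cubes, which are obtained by choosing two primes in each variable cell. A cube contributes $0$ unless $A=A_0$ at all its vertices. In that case it contributes $\prod_{i,j}\Xi'_{ij}(\nabla M^\flat_{ij})$, where $\nabla$ is the alternating sum over the vertices. Cubes with a repeated prime have proportion $O(\exp(-L^{10}))$.

Fix an entry $(i,j)$ and the primes at the indices $i$ and $j$. Let $h'$ be the number of other variable indices, and let $\ell_l,\ell_l'$ $(1\le l\le h')$ be their pairs of primes. On this face of the cube, $\phi_m$ is the specialization at $t_l=\pm1$ of a single homomorphism with
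\[
\tau_{\ell_l}\mapsto t_l,\qquad\tau_{\ell_l'}\mapsto-t_l .
\]
The entry $M^\flat_{ij}$ involves only row $i$, column $j$, and the rows and columns of $M_0$. The Fox derivatives occurring in it are the same elements of $\Z_2[[F]]$ throughout the face. The signs $\chi(y_\ell)$ occurring in it are constant, because $A=A_0$. Moreover $M_0$ is invertible over the local ring $R[t_1,\dots,t_{h'}]/(t_l^2-1)$. So $M^\flat_{ij}$ is the specialization of an element of this ring. Its alternating sum over the face is $\pm2^{h'}$ times the coefficient of $t_1\cdots t_{h'}$.

We have $h'\ge h+1$ unless $i$ and $j$ are distinct variable indices, in which case $h'=h$. By (a) and (b), only the entry $(q,p)$ contributes, and only through its coefficient of $t_1\cdots t_h$ modulo $\fm$.

\emph{The bilinear sum.} Fix all primes of the cube except the first prime at each of the indices $q$ and $p$. We denote these two primes by $q$ and $p$. Put
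\[
K=\Q\bigl(\sqrt{\ell_1\ell_1'},\dots,\sqrt{\ell_h\ell_h'}\bigr).
\]
Modulo $\fm$, the homomorphism above is the natural map $F\to\Gal(K/\Q)=\langle t_1,\dots,t_h\rangle$. The condition that $A=A_0$ on the cube consists of a condition on $q$, a condition on $p$, and a prescribed value of $(q/p)$. The first two conditions force $q$ and $p$ to split in $K$.

Let $\psi$ be the coefficient of $t_1\cdots t_h$, viewed as a linear form on $\F_2[\Gal(K/\Q)]$. The entry $M^\flat_{qp}$ is $\phi(\partial_qy_p)$ minus a product $(\text{row }q)M_0^{-1}(\text{column }p)$. Modulo $\fm$, the matrix $M_0$ does not depend on $p$ or $q$. The row depends only on $q$, the column depends only on $p$, and each takes $\exp(O(L))$ values.

Split the average according to these values, and use (c). We obtain $\exp(O(L))$ means of the form
\[
\E\,f(q)g(p)(-1)^{\psi(\partial_qy_p)}\frac{1\pm(q/p)}2 .
\]
The symbol $(q/p)$ is given by the augmentation of $\partial_qy_p$. Since $h\ge1$, the form $\psi$ is neither zero nor the augmentation. So Lemma~\ref{lem:bilinear} bounds each mean by $\exp(-L^{10})$. Taking the $2^{h+2}$-th root proves the theorem.
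\end{proof}

The theorem controls only the residue modulo $\fm$ of each digit. The next lemma shows that this is enough.

\begin{lemma}\label{lem:measure}
Let $\mu$ be a finite Borel measure on the $\kappa\times(\kappa+1)$ matrices over $R$. Assume that:
\begin{enumerate}
\item $I(M)+2R$ is open for almost all $M$;
\item for each $h\ge1$, the image of $\mu$ modulo $2^h\fm$ is invariant under translation by matrices divisible by $2^h$.
\end{enumerate}
Then $I(M)$ is open for almost all $M$.
\end{lemma}
\begin{proof}
Under (1), $R/I(M)$ is finitely generated over $\Z_2$. If $I(M)$ is not open, it thus has a finite non-empty set of zeros $\xi\colon R\to\overline\Z_2$. Suppose that this happens with positive measure. By countable additivity, we can then find a finite extension $K/\Q_2$, a compact set $\mathcal U$ of $\mathcal O_K$-points of $R$, and a Borel set $\mathcal B$ of positive measure with the following property. Each $M\in\mathcal B$ has exactly one zero $\xi_M$ in $\mathcal U$, and the rank of $M(\xi_M)$ does not depend on $M$.

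Fix $M\in\mathcal B$ and put $\xi=\xi_M$. The localization of $R$ at $\ker\xi$ is a discrete valuation ring. So there is $w\in R^{\kappa+1}$ with $Mw=0$ and $w(\xi)\ne0$. Choose also $z\ne0$ with $z^\tr M(\xi)=0$.

Let $M'=M+2^h\Theta\in\mathcal B$ and $\xi'=\xi_{M'}$. By compactness and uniqueness, $\xi'\to\xi$ as $h\to\infty$, uniformly in $\Theta$. Since the rank is constant, $M'(\xi')$ has a left kernel vector $z'$ with $z'\to z$. Then
\[
0=z'^\tr M'(\xi')w(\xi')=2^hz'^\tr\Theta(\xi')w(\xi').
\]
Hence $z^\tr\Theta(\xi)w(\xi)\to0$ uniformly. Scale $z$ and $w(\xi)$ to primitive vectors. We see that for large $h$, the residue of $\Theta$ modulo $\fm$ lies in a fixed proper subspace.

By (2), for almost all $M\in\mathcal B$, the conditional probability of $\mathcal B$ given $M\bmod2^h$ is therefore at most $1/2$ for large $h$. But it tends to $1$ almost everywhere on $\mathcal B$, by the martingale convergence theorem. This is a contradiction.
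\end{proof}

\begin{proposition}\label{prop:inner}
Given $\varepsilon$, $C_0$ and $s_0$, there is $N$ with the following property. For large $x$ and every regular box, with probability at least $1-\varepsilon$, the excess is at most $N$ whenever $v(\alpha)\ge1/s_0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:good}, we can choose $d$ so that $A$ is $d$-good at all levels $s\le s_0$ outside probability $\varepsilon/2$. Let $M$ be $M_s$ for $s\ge2$ and $M^*$ for $s=1$. If $\beta$ has degree greater than $d$, then $I(M)=R$. Finitely many pairs $(s,\beta)$ remain, and their kernels have bounded dimension. By Proposition~\ref{prop:rich}, outside probability $o(1)$ richness holds at all of them, and also for $\Pi^\square(0)$. We work on the event $\Omega$ where all this holds.

Fix one such pair. We first show that $I(M)+2R$ contains a power of $\fm$ depending only on $s$ and $d$. Since $T^s\in2R$, it suffices to work modulo $(2,T)$. If $s=1$ or $\beta\ne0$, we get a quotient of a completion of $\F_2[u]$, and the gcd condition applies.

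Otherwise we get a quotient of $\F_2[[u,u']]/(uu')$. On the branch $u'=0$, some minor has order at most $d$ by the gcd condition. On the branch $u=0$, the minors include $(u')^{n(s/2)}$ times those of $\Pi_{s/2}(1/u')$. One of these has order at most $d$ by the degree condition. So the ideal contains $u^{d+1}$ and $(u')^{d+1}$, as required.

Next we claim that $\Pr(\Omega\text{ and }\fm^j\not\subseteq I(M))$ is as small as we wish, once $j$ and $x$ are large. If not, there are regular boxes with $x_j\to\infty$ on which these probabilities stay above a positive constant. We may assume this remains so when the size of $\Sch(M)$ is also fixed. Let $\mu$ be a weak limit of the laws of $\Sch(M)$ restricted to $\Omega$ and to this size.

The conditions $\fm^j\not\subseteq I(M)$ define a decreasing sequence of open and closed sets. So $I(M)$ fails to be open on a set of positive $\mu$-measure. However, $\mu$ satisfies condition (1) of Lemma~\ref{lem:measure} by the uniform bound above. It satisfies condition (2) by Theorem~\ref{thm:digit}, summed over the at most $\exp(3L^2)$ matrices $A_0$. This contradiction proves the claim.

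Thus, with the required probability, $I(M)$ contains a fixed power $2^{N_1}$ for all pairs $(s,\beta)$. By \eqref{eq:inJ} and \eqref{eq:inJ1}, the excess is at most $N_1$, except when $m\equiv1\pmod8$, $s=1$ and $\beta=0$. In that case it is at most $N_1+v(\alpha/2)$.

In this last case $R=\Z_2[[u]]$. Apply Theorem~\ref{thm:digit} to $M^\square$ and put $u=0$. Every weak limit of the laws of $\Sch(M^\square)(0)$ on $\Omega$, for a fixed size, has uniform digits after the first. It is therefore a multiple of Haar measure on square matrices with entries in $2\Z_2$. The singular matrices have measure zero. So there is $N_2$ such that $v(\det M^\square(0))\le N_2$ outside an event of arbitrarily small probability. Then $v(\det M^\square(\alpha))\le N_2$ whenever $v(\alpha/2)>N_2$. By \eqref{eq:inJ1}, the excess is at most $N_1+N_2$ in all cases.
\end{proof}

\section{Proofs of the main theorems}\label{sect:end}

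\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $\varepsilon$, choose $Y$ and $C_0$ by Proposition~\ref{prop:box}. Then choose $s_0>1/\varepsilon$ by Proposition~\ref{prop:outer}, and an integer $N\ge1$ by Proposition~\ref{prop:inner}. The regular boxes are disjoint subsets of $[1,2x]$. Hence all but $O(\varepsilon x)$ of the $m\le x$ lie in a regular box and satisfy the assumption of Proposition~\ref{prop:sandwich}.

On a regular box $\sigma\le2s_0L^2$, and at least $L/50$ of the $s_i$ equal $1$. So both parts of Corollary~\ref{cor:upper} apply, and they give the upper bounds. The lower bounds are Theorem~\ref{thm:all} and the limit $n\to\infty$ of the first inequality in \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stat}]
Put $r_e=\#\{p\mid m:s_p\ge2^e\}$, $w_0=1$, and $w_e=2^{e-1}$ for $e\ge1$. Then
\[
\sigma=\sum_ew_er_e,\qquad G_n=\sum_ew_e\sum_{0\le j<r_e}\min\{n,j\}.
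\]
By \eqref{eq:norton}, with probability $1-o(1)$ we have $r_e=0$ whenever $2^e>L^2$. We restrict the sums to the remaining $e$. For these, the Tur\'an--Kubilius inequality gives $\E(r_e-2^{-e}L)^2\ll2^{-e}L$. Hence $\sigma$ and $\sum_ew_e(r_e-2^{-e}L)^2$ are $O(L^{1.1})$ with probability $1-o(1)$. By Theorem~\ref{thm:main}, we may therefore replace $a_n$, $\nu_2(k)$ and $n_0$ by $G_n$, $G_\infty$ and $r$.

For $n=\lfloor tL\rfloor$, the $e$-th term of $G_n/L^2$ tends in probability to
\[
\tfrac12w_e\bigl(4^{-e}-(2^{-e}-t)_+^2\bigr).
\]
The terms with $e>e_0$ have total mean $O(2^{-e_0})+o(1)$. Since $\sum_ew_e4^{-e}=3/2$, this proves (1).

Expanding $G_\infty=\sum_ew_e\binom{r_e}2$ around $r_e=2^{-e}L$ gives, with probability $1-o(1)$,
\[
G_\infty=Lf(m)-\tfrac34L^2+O(L^{1.1}),\qquad f(m)=\sum_{p\mid m}\bigl(1+\tfrac12\log_2s_p\bigr).
\]
The primes with $s_p=2^e$ have density $2^{-e-1}$. By \eqref{eq:norton},
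\[
\sum_{p\le x}\frac{f(p)}p=\frac32L+O(1),\qquad
\sum_{p\le x}\frac{f(p)^2}p=\frac{11}4L+O(1),
\]
and $\sum_{p\le x}f(p)^3/p\ll L$. The Kubilius--Shapiro central limit theorem \cite[Theorem 12.2]{El} thus applies to $f$, and likewise to $r$. The limit law is unaffected by conditions at finitely many primes, so it persists on the odd square-free integers. This proves (2).
\end{proof}

\end{document}
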